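\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cT{\mathcal{T}}
\newcommand\cU{\mathcal{U}}
\newcommand\bP{\mathbf{P}}
\newcommand\bQ{\mathbf{Q}}
\newcommand\frb{\mathfrak{b}}
\newcommand\frg{\mathfrak{g}}
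\newcommand\frl{\mathfrak{l}}
\newcommand\frn{\mathfrak{n}}
\newcommand\frp{\mathfrak{p}}
\newcommand\frt{\mathfrak{t}}
\newcommand\frv{\mathfrak{v}}
\newcommand\Bun{\mathrm{Bun}}
\newcommand\Hk{\mathrm{Hk}}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\IC{\mathrm{IC}}
\newcommand\Diff{\mathrm{Diff}}
\newcommand\Ad{\mathrm{Ad}}
\newcommand\ad{\mathrm{ad}}
\newcommand\rad{\mathrm{rad}}
\newcommand\Kos{\mathrm{Kos}}
\newcommand\Rep{\mathrm{Rep}}
\newcommand\ssupp{\mathrm{SS}}
\newcommand\spn{\mathrm{sp}}
\newcommand\dG{G^{\vee}}
\newcommand\ph{\varphi}
\newcommand\ot{\otimes}
\newcommand\Lot{\otimes^{\mathbf{L}}}
\newcommand\ov{\overline}
\newcommand\wt{\widetilde}
\newcommand\wh{\widehat}
\newcommand\na{\natural}
\newcommand{\tl}[1]{[\![#1]\!]}
\newcommand{\lr}[1]{(\!(#1)\!)}
\newcommand\sss{\subsubsection}

\title{Hecke eigenmodules for convergent isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
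\subjclass[2020]{14D24, 14F30, 12H25}
\keywords{Geometric Langlands, arithmetic $D$-modules, radius of convergence, global nilpotent cone}

\begin{document}

\begin{abstract}
We attach a nonzero holonomic Hecke eigenmodule over Berthelot's arithmetic differential operators to every irreducible convergent $\dG$-isocrystal on a smooth projective curve in characteristic $p$. Here $G$ is any reductive group whose Weyl group has order prime to $p$. The main step shows that a de Rham Hecke eigensheaf has exactly the same $p$-adic radius of convergence as its eigenvalue. We prove this equality for every radius, and also in the presence of tame ramification.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Geometric Langlands with $p$-adic coefficients}
Let $R$ be a complete discrete valuation ring with fraction field $K$ of characteristic zero and algebraically closed residue field $k$ of characteristic $p$. Let $X_k$ be a connected smooth projective curve over $k$, and choose a smooth projective lift $X$ over $R$. Let $G$ be a split connected reductive group with Weyl group $W$ and dual group $\dG$.

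There are two kinds of local systems on $X_k$ with coefficients of characteristic zero: $\ell$-adic local systems and convergent isocrystals. For each kind, the basic existence problem of the geometric Langlands program asks whether every irreducible $\dG$-local system is the eigenvalue of a nonzero Hecke eigensheaf on $\Bun_G(X_k)$.

With $\ell$-adic coefficients the problem was solved for $\mathrm{GL}_n$ in \cite{FGV,Ga}. For general $G$, Gaitsgory and Raskin \cite{GR2} apply nearby cycles to the equivalence in characteristic zero \cite{GLC}. They left as a conjecture that no eigensheaf is killed in the process. The recent preprint \cite{OAI} proves that conjecture under restrictions on $p$.

Less is known for isocrystals, where the automorphic objects are Berthelot's arithmetic $D$-modules. Abe \cite{Abe} proved the correspondence between $F$-isocrystals and automorphic forms for $\mathrm{GL}_n$. Xu and Zhu \cite{XZ} established the geometric Satake equivalence for arithmetic $D$-modules and realized the Bessel $F$-isocrystals as Hecke eigenvalues; further rigid connections are studied in \cite{XY}. The works \cite{BB,CZ,BT} concern differential operators modulo $p$, so their coefficients have characteristic $p$. In this paper we solve the existence problem for convergent isocrystals when $p\nmid |W|$.

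\subsection{Arithmetic Hecke eigenmodules}
Our first result is the following.

\begin{theorem}[See Theorem \ref{th:exist}]\label{th:intro exist}
Assume $p\nmid |W|$. Let $\sigma$ be an irreducible convergent $\dG$-isocrystal on $X_k$. After a finite extension of $K$, there is a nonzero holonomic arithmetic $D$-module on $\Bun_G(X_k)$ which is a Hecke eigenmodule with eigenvalue $\sigma$.
\end{theorem}

No Frobenius structure on $\sigma$ is assumed. Holonomicity is meant in the homological sense of \cite{Ca}. We do not address uniqueness or overholonomicity of the eigenmodule, nor Frobenius structures on it.

The candidate is easy to describe, and is the analog of the one in \cite{GR2}. View $\sigma$ as a de Rham local system on $X_K$, and let $\cM$ be its eigensheaf on $\Bun_G(X_K)$. Extend scalars to Berthelot's ring $\cD^\dagger_\QQ$ to get a module $\cM^\dagger$. It inherits the Hecke property. However, this extension of scalars kills many modules, for example any rank one connection whose generic radius of convergence is less than $1$. The issue is to prove that $\cM^\dagger\neq0$.

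\subsection{Radii of convergence}
For a connection on the generic fiber of a smooth $R$-scheme, let $\rad\in(0,1]$ denote Dwork's generic radius of convergence at the Gauss point. A de Rham local system $\sigma$ on $X_K$ is a convergent isocrystal precisely when $\rad(\sigma)=1$. We show that the geometric Langlands correspondence preserves this invariant.

\begin{theorem}[See Corollaries \ref{c:dagger} and \ref{c:radius}]\label{th:intro rad}
Assume $p\nmid|W|$. Let $\sigma$ be any de Rham $\dG$-local system on $X_K$, and let $\cM$ be a nonzero holonomic Hecke eigenmodule on $\Bun_G(X_K)$ with eigenvalue $\sigma$.
\begin{enumerate}
\item We have $\cM^\dagger\ne0$ if and only if $\rad(\sigma)=1$.
\item On any component of $\Bun_G$ where $\cM$ is generically nonzero, we have $\rad(\cM)=\rad(\sigma)$.
\end{enumerate}
\end{theorem}

Over a number field, part (2) holds at almost all places. Hence an eigensheaf satisfies Bombieri's condition from the theory of $G$-functions if and only if its eigenvalue does (Corollary \ref{c:Bombieri}).

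In the body of the paper, Theorem \ref{th:intro rad} is proved for bundles carrying a reduction to a maximal unipotent subgroup at finitely many points. It therefore transfers tamely ramified holonomic eigenmodules to characteristic $p$ as well, whenever they are given in characteristic zero. For the construction of tame eigensheaves in characteristic zero, see \cite{Fa}.

\subsection{Nilpotence of supports}
For each radius $\rho<1$ in $|p|^\QQ$ we use an integral ring of differential operators whose reduction is finite over the cotangent bundle of the special fiber. This assigns to $\cM$ a closed subset $\ssupp_\rho(\cM)\subset T^*\Bun_G(X_k)$, which need not be conic. Over the generic point, a nonzero covector first appears in it when $\rho$ reaches $\rad(\cM)$. The heart of the paper is Theorem \ref{th:main}: as long as $\rho<\rad(\sigma)$, the set $\ssupp_\rho(\cM)$ lies in the global nilpotent cone. That cone is conic and half-dimensional, which prevents the support from disappearing as $\rho$ grows.

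The set $\ssupp_\rho$ is a variant of the $p$-support studied by Kontsevich and Bitoun \cite{Bi}. For small $\rho$ our rings are the deformed rings of differential operators of \cite{AW}. For a discrete set of radii they are Berthelot's rings of finite level \cite{Be1}, whose centers are described in \cite{GLQ}. A related interpolation between levels $0$ and $1$ appears in \cite{Do}, and the upper bound for supports of direct images is modeled on \cite{BB,Bi}.

To detect a non-nilpotent Higgs field, we modify it by a central cocharacter of a Levi subgroup and obtain an isolated point of a cotangent correspondence. This idea is taken from the proof in \cite{AGKRRV} that Hecke eigensheaves have nilpotent singular support, a converse to \cite{NY1}. What we add is that such an isolated point survives in the direct image at every radius, and after inverting $p$ (Proposition \ref{p:push}), together with a non-vanishing criterion (Proposition \ref{p:persist}).

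\section{Generalities on supports and radii}

Let $\varpi$ be a uniformizer of $R$, and put $\theta=|p|^{1/(p-1)}$. A bar denotes reduction modulo $\varpi$. Schemes are separated and of finite type, and smooth schemes are equidimensional. We regard a $D$-module on the generic fiber $Y_K$ of a smooth $R$-scheme $Y$ as a quasi-coherent sheaf on $Y$. All $D$-modules are left modules, $f^*$ is the naive pullback, and $f_+$ is the derived direct image. We replace $K$ by a finite extension whenever convenient. This changes neither $k$ nor the supports and radii defined below.

\subsection{Differential operators of a given radius}
Call $\rho$ {\em admissible} if $\rho\in|p|^\QQ$ and $\rho<1$. For such $\rho$, let $q\ge 1$ be the smallest power of $p$ with $\rho^q<\theta$, and fix $\hbar\in R$ with
\begin{equation*}
|\hbar|=\rho^q/\theta.
\end{equation*}
Then $\varpi$ divides $\hbar$. If $q>1$, then $\rho^q\ge\theta^p=|p|\theta$, so $\hbar$ divides $p$.

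Let $Y$ be smooth over $R$ of relative dimension $d$. Let $\Diff_Y^{\le n}\subset D_{Y_K}$ be Grothendieck's sheaf of differential operators of order $\le n$ on $Y/R$. Define $\cD_Y=\cD_{Y,\rho}$ to be the subring of $D_{Y_K}$ generated by $\Diff_Y^{\le q-1}$ and $\hbar\,\Diff_Y^{\le q}$. Given \'etale coordinates $x_1,\dots,x_d$, write $\xi_1,\dots,\xi_d$ for the fiber coordinates on $T^*Y_k$, and put
\begin{equation*}
\partial^{[n]}=\partial^n/n!,\qquad \zeta_i=\hbar\,\partial_i^{[q]}.
\end{equation*}

\begin{lemma}\label{l:ring}
\begin{enumerate}
\item The operators $\partial^{[r]}\zeta^j$, with $0\le r_i<q$ and $j_i\ge0$, form an $\cO_Y$-basis of $\cD_Y$. The sections of $\cD_Y$ over an affine open form a Noetherian ring.
\item There is a canonical ring homomorphism $\psi_Y$ from $\cO_{T^*Y_k}$ to the center of $\ov\cD_Y$, given in coordinates by $a\mapsto a^q$ for $a\in\cO_{Y_k}$ and $\xi_i\mapsto\zeta_i$. It makes $\ov\cD_Y$ a finite $\cO_{T^*Y_k}$-module.
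\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $n=r+qj$, the operator $\partial^{[r]}\zeta^j$ is a unit multiple of $c_n\partial^{[n]}$, where $c_n=\prod_i\hbar^{j_i}j_i!$. Since $c_{n'}$ divides $c_n$ for $n'\le n$, the Leibniz rule shows that the left $\cO_Y$-span of these operators is stable under right multiplication by $\cO_Y$. If $0\le r,r'<q$ and $r+r'\ge q$, then $\binom{r+r'}{r}$ is divisible by $p$, hence by $\hbar$. Thus $\partial_i^{[r]}\partial_i^{[r']}\in R\,\partial_i^{[r+r'-q]}\zeta_i$. It follows that the span is a ring, and so it equals $\cD_Y$. Its associated graded ring for the order filtration is commutative and finitely generated over $\cO_Y$, which gives the Noetherian property.

(2) For $a\in\cO_Y$ we have $[\zeta_i,a]\in\hbar\,\Diff_Y^{\le q-1}$. Also $\partial^{[r]}(a^q)\equiv0\bmod p$ when $r\ne0$ and all $r_i<q$. Hence $\zeta_i$ and $a^q$ are central modulo $\varpi$.

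To see that $\psi_Y$ is intrinsic, let $v=\sum a_i\partial_i$ be a vector field, and let $P\in\Diff_Y^{\le q}$ have symbol $v^q/q!$. Then $P\equiv\sum_{|n|=q}a^n\partial^{[n]}$ modulo $\Diff_Y^{\le q-1}$. The terms with all $n_i<q$ lie in $\cD_Y$. Therefore $\hbar P\equiv\sum a_i^q\zeta_i$ modulo $\varpi\cD_Y$, and this describes $\psi_Y(v)$ without coordinates. Finiteness follows from (1), as $k$ is perfect.
\end{proof}

\subsection{Supports}
Let $\cM$ be a coherent $D_{Y_K}$-module. A {\em lattice} in $\cM$ is a coherent $\cD_Y$-submodule $\cM^\circ$ with $\cM^\circ[1/\varpi]=\cM$. Through $\psi_Y$, its reduction $\ov\cM=\cM^\circ/\varpi\cM^\circ$ is a coherent sheaf on $T^*Y_k$.

\begin{defn}
The {\em support of $\cM$ at radius $\rho$} is the closed subset
\begin{equation*}
\ssupp_\rho(\cM)=\mathrm{Supp}(\ov\cM)\subset T^*Y_k.
\end{equation*}
For a bounded complex with coherent cohomology, take the union over its cohomology modules.
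\end{defn}

Any two lattices are commensurable. By the usual argument, their reductions have finite filtrations with the same graded pieces up to order. So $\ssupp_\rho(\cM)$ does not depend on the lattice. Using induced lattices on submodules and quotients, we see that the support of an extension is the union of the supports of its two terms. Using external products of lattices, we get
\begin{equation}\label{box}
\ssupp_\rho(\cM\boxtimes\cM')=\ssupp_\rho(\cM)\times\ssupp_\rho(\cM').
\end{equation}

\begin{lemma}\label{l:mono}
Let $\rho<\rho'$ be admissible. If $\ssupp_\rho(\cM)$ does not meet the zero section, then $\ssupp_{\rho'}(\cM)$ is empty.
\end{lemma}
\begin{proof}
Use primes for the objects attached to $\rho'$. Either $q<q'$, or $q=q'$ and $|\hbar|<|\hbar'|$. In both cases $\cD_Y\subset\cD'_Y$ and $\zeta_i\in\varpi\cD'_Y$. The hypothesis says that $\cM^\circ=\varpi\cM^\circ+\sum\zeta_i\cM^\circ$ locally. So the lattice $\cD'_Y\cM^\circ$ has zero reduction.
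\end{proof}

Let $f:Z\to Y$ be smooth of relative dimension $e$. It gives maps
\begin{equation*}
T^*Z_k\xleftarrow{\ df\ }Z_k\times_{Y_k}T^*Y_k\xrightarrow{\ f^\na\ }T^*Y_k,
\end{equation*}
and we identify the middle term with its image under the closed embedding $df$. By {\em adapted coordinates} we mean \'etale coordinates $(x,y_1,\dots,y_e)$ on an open subset of $Z$ such that $x$ comes from coordinates on $Y$. The image of $df$ is then cut out by the $e$ functions $\xi_y$. Adapted coordinates also let us view a function $w$ on $T^*Y_k$ as a function on $T^*Z_k$.

\begin{lemma}\label{l:pull}
If $\cM^\circ$ is a lattice in $\cM$, then $f^*\cM^\circ$ is a lattice in $f^*\cM$. Its reduction is locally a direct sum of $q^e$ copies of $df_*f^{\na*}\ov\cM$. In particular,
\begin{equation*}
\ssupp_\rho(f^*\cM)=(f^\na)^{-1}\ssupp_\rho(\cM),
\end{equation*}
and the Cohen--Macaulay loci of the two reductions correspond.
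\end{lemma}
\begin{proof}
In adapted coordinates, the Leibniz rule shows that $\cO_Z\ot_{\cO_Y}\cM^\circ$ is stable under $\cD_Z$, and is generated by any set of generators of $\cM^\circ$. It also shows that, modulo $\hbar$, the operators $\zeta_y$ act by zero and each $\zeta_{x_i}$ acts by $1\ot\zeta_{x_i}$. Finally, the relative $q$-Frobenius of $Z_k/Y_k$ is finite free, with basis the monomials $y^r$ for $0\le r_j<q$. This gives the direct sum decomposition.
\end{proof}

\subsection{The generic radius}
Suppose $Y_k$ is irreducible with generic point $\eta$. The fraction field $F$ of the discrete valuation ring $\cO_{Y,\eta}$ carries the Gauss norm. Let $\cM$ be holonomic and {\em generically nonzero}, meaning that the finite-dimensional $F$-vector space $\cM_F$ is nonzero. Choose a basis $v_1,\dots,v_s$ of $\cM_F$, and use the corresponding supremum norm. For a bounded $K$-linear operator $P$ on $\cM_F$, put $\|P\|_\spn=\lim\|P^n\|^{1/n}$. The {\em generic radius of convergence} is
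\begin{equation*}
\rad(\cM)=\min\{1,\ \theta/\|\partial_1\|_\spn,\ \dots,\ \theta/\|\partial_d\|_\spn\}.
\end{equation*}
It is the largest radius $\le1$ of an open polydisc around a generic point on which all horizontal sections converge. So it does not depend on the coordinates.

We always have $\rad(\cM)\in|p|^\QQ$. Indeed, complete $F$, restrict scalars to the completion of $K(x_1,\dots,x_d)$, and treat one variable at a time. A radius less than $\theta$ is read off from a Newton polygon by the theorem of Christol and Dwork \cite[Theorem 6.5.3]{Ke}. A radius strictly between $\theta$ and $1$ is raised to the $p$th power on passing to the Frobenius antecedent \cite[Theorem 10.4.2]{Ke}, and finitely many such steps make it $\le\theta$.

\begin{lemma}\label{l:generic}
Let $\rho\le\rad(\cM)$ be admissible. Then the fiber of $\ssupp_\rho(\cM)$ over $\eta$ is nonempty. It equals $\{0\}$ if and only if $\rho<\rad(\cM)$.
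\end{lemma}
\begin{proof}
Write $\cD=\cD_{Y,\eta}$. We may compute the fiber using $M^\circ=\sum\cD v_a$. Since $|q!|=\theta^{q-1}$, we have
\begin{equation*}
\|\zeta_i\|_\spn=\bigl(\rho\,\|\partial_i\|_\spn/\theta\bigr)^q.
\end{equation*}
Thus $\|\zeta_i\|_\spn\le1$ for all $i$, and all these inequalities are strict exactly when $\rho<\rad(\cM)$. In that case $\zeta_i^nv_a\to0$, so each $\zeta_i$ is nilpotent on $M^\circ/\varpi M^\circ$, and the fiber is contained in $\{0\}$.

Let $u$ be either $1$ or a power of some $\zeta_i$. We claim that $uM^\circ\subset\varpi M^\circ$ implies $\|u\|_\spn<1$. Taking $u=1$ then shows that the fiber is nonempty. Taking powers of the $\zeta_i$ shows that the fiber can be $\{0\}$ only if $\rho<\rad(\cM)$.

To prove the claim, write $uv_a=\varpi\sum_bP_{ab}v_b$ with $P_{ab}\in\cD$. Let $l$ bound the orders of $u$ and of all $P_{ab}$. Put $M_n=\sum\cD^{\le n}v_a$, where $\cD^{\le n}$ consists of the elements of order $\le n$. For $Q\in\cD^{\le n}$ we have $[u,Q]\in\varpi\cD^{\le n+l}$, because $u$ is central modulo $\varpi$. Hence $uM_n\subset\varpi M_{n+l}$, and so $u^nM_0\subset\varpi^nM_{nl}$.

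Fix $c>1$. By Lemma \ref{l:ring}(1) and the bounds $\|\zeta_i\|_\spn\le1$, there is a constant $C$ such that all elements of $M_n$ have norm $\le Cc^n$. As $M_0$ is the unit ball, we get $\|u\|_\spn\le|\varpi|c^l$. Now let $c$ tend to $1$.
\end{proof}

\subsection{Direct images}
Let $f:Z\to Y$ be smooth of relative dimension $e$. Let $\cL$ be a coherent $D_{Z_K}$-module such that the closure of its support in $Z$ is proper over $Y$. Put
\begin{equation*}
\Sigma=\ssupp_\rho(\cL)\cap(Z_k\times_{Y_k}T^*Y_k).
\end{equation*}

\begin{prop}\label{p:push}
\begin{enumerate}
\item We have $\ssupp_\rho(f_+\cL)\subset f^\na(\Sigma)$.
\item Let $z\in\Sigma$ be a closed point. Assume that
\begin{enumerate}
\item $z$ is isolated in its fiber under $f^\na:\Sigma\to T^*Y_k$;
\item $\dim_z\Sigma\le\dim_z\ssupp_\rho(\cL)-e$;
\item for some lattice $\cL^\circ$, the sheaf $\ov\cL$ is Cohen--Macaulay at $z$.
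\end{enumerate}
Then $f^\na(z)\in\ssupp_\rho(f_+\cL)$.
\end{enumerate}
\end{prop}

The proof occupies the remainder of this subsection. We may assume that $Y$ is affine with \'etale coordinates. Put $A=\Gamma(Y,\cD_Y)$, and fix a lattice $\cL^\circ$, chosen as in (c) when proving (2).

\sss{An integral direct image}\label{sss:integral}
By Lemma \ref{l:ring}(1), our rings are stable under formal adjoints. So the usual exchange of left and right actions turns the $(\cD_Z,f^{-1}\cD_Y)$-bimodule $f^*\cD_Y$ into an $(f^{-1}\cD_Y,\cD_Z)$-bimodule
\begin{equation*}
\cT=f^{-1}\cD_Y\ot_{f^{-1}\cO_Y}\omega_{Z/Y}.
\end{equation*}
It is an integral form of the transfer bimodule. Set
\begin{equation*}
\cC=\cT\Lot_{\cD_Z}\cL^\circ,\qquad C=\mathbf{R}\Gamma(Z,\cC).
\end{equation*}
Then $C\ot_RK$ computes $f_+\cL$.

The $A$-modules $H^i(C)$ are finitely generated. Indeed, $\cL^\circ$ has a left resolution by modules $\cD_Z\ot_{\cO_Z}\cF$, where $\cF$ is a coherent sheaf whose support is proper over $Y$. For such a module the construction gives $A\ot_{\cO(Y)}\mathbf{R}\Gamma(Z,\omega_{Z/Y}\ot\cF)$. In particular, the torsion-free quotient of $H^i(C)$ is a lattice in $H^if_+\cL$.

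\sss{Reduction modulo $\varpi$}
In adapted coordinates, consider the map
\begin{equation*}
\ov\cD_Z/(\zeta_y)\longrightarrow(f^*\ov\cD_Y)^{\oplus q^e},\qquad P\longmapsto\bigl(P(y^r\ot1)\bigr)_{0\le r_j<q}.
\end{equation*}
If $Q$ is a basis operator in the $x$-derivatives, then $\partial_y^{[s]}Q$ is sent to $\bigl(\binom rs y^{r-s}\ot Q\bigr)_r$. The matrix $\bigl(\binom rs y^{r-s}\bigr)$ is unitriangular, so the map is an isomorphism of $\ov\cD_Z$-modules. Moreover, for $w\in\cO(T^*Y_k)$, the right action of $\psi_Y(w)$ on $f^*\ov\cD_Y$ agrees with the left action of $\psi_Z(w)$, as in the proof of Lemma \ref{l:pull}.

Now take adjoints, and resolve $\ov\cD_Z/(\zeta_y)$ by the Koszul complex of the central regular sequence $\zeta_y$. Locally on $Z_k$ we obtain an $\cO(T^*Y_k)$-linear isomorphism
\begin{equation}\label{koszul}
(\cC\Lot_Rk)^{\oplus q^e}\simeq\Kos(\xi_y;\ov\cL).
\end{equation}
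The cohomology sheaves of the right side are coherent on $T^*Z_k$ and supported on $\Sigma$.

If $w$ vanishes on the closed set $f^\na(\Sigma)$, it therefore acts nilpotently on $H^i(C\Lot_Rk)$. The latter contains $H^i(C)/\varpi H^i(C)$, which surjects onto the reduction of a lattice in $H^if_+\cL$. This proves (1).

We also see that $C$ is bounded. For $|i|\gg0$, the finitely generated module $H^i(C)$ is torsion because $f_+\cL$ is bounded, and $\varpi$ is bijective on it by \eqref{koszul}.

\sss{Local cohomology modulo $\varpi^n$}\label{sss:loc coh}
Let $b=f^\na(z)$, and let $w_1,\dots,w_s$ generate its maximal ideal. Lift each $\psi_Y(w_i)$ to $\wt w_i\in A$. If $u\in A$ is central modulo $\varpi^j$ with $j\ge1$, then for all $a\in A$,
\begin{equation*}
[u^p,a]\equiv p\,u^{p-1}[u,a]\equiv0\mod\varpi^{j+1}.
\end{equation*}
Fix $n\ge1$. By this congruence, the elements $u_i=\wt w_i^{\,p^{n-1}}$ are central in $A_n=A/\varpi^nA$. Let $\Gamma_b$ be the functor on complexes of $A_n$-modules, or of sheaves of $A_n$-modules, given by tensoring with the complex of flat bimodules
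\begin{equation*}
\bigotimes_{i=1}^s\bigl(A_n\to A_n[u_i^{-1}]\bigr).
\end{equation*}
On modules killed by $\varpi$, it computes local cohomology at the point $b\in T^*Y_k$.

Suppose, for a contradiction, that $b\notin\ssupp_\rho(f_+\cL)$. Let $L_i$ be the torsion-free quotient of $H^i(C)$. Then $\Gamma_b(L_i/\varpi L_i)=0$, and hence $\Gamma_b(L_i/\varpi^nL_i)=0$. The torsion submodules of the finitely many nonzero $H^i(C)$ are each killed by a fixed power of $\varpi$. Thus there is an integer $a$, {\em independent of $n$}, such that
\begin{equation}\label{bounded}
\varpi^a\cdot H^*\bigl(\Gamma_b(C\Lot_RR/\varpi^n)\bigr)=0.
\end{equation}

\sss{The contribution of $z$}
For $1\le j\le n$, put $\cK_j=\Gamma_b(\cC\Lot_RR/\varpi^j)$. This is a bounded complex of sheaves on $Z_k$. Cohomology on a Noetherian space commutes with filtered colimits, so
\begin{equation*}
\mathbf{R}\Gamma(Z_k,\cK_n)=\Gamma_b(C\Lot_RR/\varpi^n).
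\end{equation*}
The projection $(f^\na)^{-1}(b)\to Z_k$ is a closed embedding. By \eqref{koszul}, $\cK_1$ is supported on the image of $\Sigma\cap(f^\na)^{-1}(b)$. So is each $\cK_j$, being an iterated extension of copies of $\cK_1$. By (a), the image $z_0$ of $z$ is an isolated point of this closed set. Let $P_j$ be the stalk of $\cK_j$ at $z_0$. Then $P_n$ is a direct summand of $\mathbf{R}\Gamma(Z_k,\cK_n)$.

By (b) and (c), the functions $\xi_y$ form a regular sequence on $\ov\cL_z$. The quotient $Q=\ov\cL_z/(\xi_y)\ov\cL_z$ is a nonzero Cohen--Macaulay module, say of dimension $\delta$. By (a) and \eqref{koszul}, $P_1^{\oplus q^e}$ is the local cohomology of $Q$ at $z$. Hence $P_1$ is nonzero and concentrated in degree $\delta$.

By induction, every $P_j$ is concentrated in degree $\delta$. The triangles
\begin{equation*}
P_{n-1}\to P_n\to P_1,\qquad P_1\to P_n\to P_{n-1}
\end{equation*}
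then give a surjection $H^\delta(P_n)\to H^\delta(P_1)$ and an injection $H^\delta(P_1)\to H^\delta(P_n)$. Their composite is multiplication by $\varpi^{n-1}$, which is therefore nonzero. For $n>a$ this contradicts \eqref{bounded}, and Proposition \ref{p:push} is proved. \qed

\subsection{A non-vanishing criterion}

\begin{prop}\label{p:persist}
Let $Y$ be smooth over $R$ of relative dimension $d$. Let $\cM$ be a holonomic $D_{Y_K}$-module such that the closure of its support meets $Y_k$. Let $\Lambda\subset T^*Y_k$ be a closed conic subset of dimension $\le d$, and let $0<r\le1$. If $\ssupp_\rho(\cM)\subset\Lambda$ for all admissible $\rho<r$, then $\ssupp_\rho(\cM)\ne\varnothing$ for all admissible $\rho\le r$.
\end{prop}
\begin{proof}
Let $Z\subset Y$ be the closure of the support. It is flat over $R$. Shrink $Y$ around a generic point of $Z_k$, so that $Z_0=(Z_k)_{\mathrm{red}}$ is smooth, irreducible, and contained in every component of $Z$. Put $a=\dim Z_0$. Then $Z_K$ has pure dimension $a$.

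Choose a closed point $y\in Z_0$ with $\dim\Lambda_y\le d-a$. A general $a$-dimensional subspace of $T_y^*Y_k$ meets $\Lambda_y$ and the conormal space of $Z_0$ at most in $0$. Choose functions whose differentials at $y$ form a basis of such a subspace. After shrinking $Y$ around $y$, they define a smooth map $f:Y\to\mathbb{A}^a_R$ with two properties: $f|_Z$ is quasi-finite at $y$, and $\Lambda$ meets the image of $df$ only in the zero section.

We now use \'etale localization of quasi-finite morphisms \cite[Tag 02LK]{St}. There are an \'etale neighborhood $(V,v)$ of $f(y)$, and an open neighborhood $Y'$ of $(y,v)$ in $Y\times_{\mathbb{A}^a}V$, such that the preimage $Z'$ of $Z$ in $Y'$ is finite over $V$. We may assume that $V$ and $V_k$ are irreducible. Let $f':Y'\to V$ be the projection, and put $\cM'=H^0f'_+(\cM|_{Y'})$.

Over a dense open subset of $V_K$, the map $Z'_K\to V_K$ is finite \'etale and surjective. There $\cM|_{Y'}$ is, by Kashiwara's theorem and after further shrinking, the direct image of a nonzero connection on $Z'_K$. So $\cM'$ is generically nonzero.

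By Lemma \ref{l:pull} and Proposition \ref{p:push}(1), $\ssupp_\rho(\cM')$ lies in the zero section for all admissible $\rho<r$. If $\rad(\cM')<r$, this contradicts Lemma \ref{l:generic} for the admissible radius $\rho=\rad(\cM')$. So $\rad(\cM')\ge r$. The same lemma now gives $\ssupp_\rho(\cM')\ne\varnothing$ for admissible $\rho\le r$. Applying Proposition \ref{p:push}(1) and Lemma \ref{l:pull} again, we get $\ssupp_\rho(\cM)\neq\varnothing$.
\end{proof}

\subsection{Completion}
Let $\wh Y$ be the formal completion of $Y$ along $Y_k$. For $\rho=\theta^{1/p^m}$ we have $q=p^{m+1}$ and $|\hbar|=|p|$. Then $\cD_{Y,\rho}$ is generated over $\cO_Y$ by the $\partial_i^{[p^j]}$ with $j\le m$, so it is Berthelot's ring $\cD_Y^{(m)}$. Recall from \cite{Be1} that
\begin{equation*}
\cD^\dagger_{\wh Y,\QQ}=\varinjlim_m\ \wh\cD^{(m)}_{Y}\ot_RK.
\end{equation*}
By an {\em arithmetic $D$-module} we mean a coherent module over this sheaf of rings. Following \cite{Ca}, we call it {\em holonomic} if its Ext sheaves into $\cD^\dagger_{\wh Y,\QQ}$ vanish outside degree $d$. The arithmetic $D$-modules that are coherent over $\cO_{\wh Y}\ot K$ are the convergent isocrystals on $Y_k$. For a coherent $D_{Y_K}$-module $\cM$, put
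\begin{equation*}
\cM^\dagger=\cD^\dagger_{\wh Y,\QQ}\ot_{D_{Y_K}}\cM.
\end{equation*}

\begin{lemma}\label{l:dagger}
\begin{enumerate}
\item The functor $\cM\mapsto\cM^\dagger$ is exact and preserves holonomicity. It commutes with smooth pullbacks, external products and proper direct images.
\item We have $\cM^\dagger\ne0$ if and only if $\ssupp_\rho(\cM)\ne\varnothing$ for every admissible $\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The $\varpi$-adic completion of a Noetherian $R$-algebra is flat over it on both sides. Hence $\cD^\dagger_{\wh Y,\QQ}$ is flat over $D_{Y_K}$. This gives exactness, and shows that the Ext sheaves above are obtained from those of $\cM$ by extension of scalars.

For the three operations on arithmetic $D$-modules, see \cite{Be2}. In each case there is a natural comparison map, which we may test on the terms of a left resolution. For external products and smooth pullbacks the question is local, so we may use free modules. The first case is then the definition. The second follows from the relative Spencer resolutions of the algebraic and arithmetic transfer bimodules. For a proper map $f:Z\to Y$ we use modules induced from coherent sheaves $\cF$ on $Z$. By the theorem on formal functions, both sides are then induced from the completion of $\mathbf{R}f_*(\omega_{Z/Y}\ot\cF)$.

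(2) By Lemma \ref{l:mono}, a support that is empty at one radius is empty at all larger radii. So we may assume that $Y$ is affine and consider only the radii $\rho_m=\theta^{1/p^m}$. Let $M_m$ be the $\varpi$-adic completion of the global sections of a $\cD_Y^{(m)}$-lattice in $\cM$. It is torsion-free, and it vanishes exactly when $\ssupp_{\rho_m}(\cM)$ is empty.

The module $\cM^\dagger$ is determined by its global sections $\varinjlim M_m\ot K$; see \cite[\S3.6]{Be1}. A fixed finite set of generators of $\cM$ generates every term of this colimit. Hence the colimit vanishes if and only if one of its terms does.
\end{proof}

\section{Higgs fields and Hecke correspondences}

We collect here the geometry in characteristic $p$ that is needed to apply Propositions \ref{p:push} and \ref{p:persist} to the moduli of bundles.

\subsection{Groups}\label{ss:groups}
From now on $G$ is split connected reductive over $R$ and $p\nmid|W|$. Fix a split maximal torus $T$ and a Borel subgroup $B=TN$. We write $\frg,\frb,\frn,\frt$ for the Lie algebras over $k$.

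The prime $p$ is very good for $G$, and $G_k$ is separably isogenous to the product of a torus and a simply connected group. So $\frg$ has a nondegenerate invariant symmetric form $(\ ,\ )$, which we use to identify $\frg^*$ with $\frg$. It is nondegenerate on $\frt$, and $\frn^\perp=\frb$.

We use the following facts \cite[\S\S2, 5]{Ja}. There are finitely many nilpotent orbits in $\frg$, and their orbit maps are separable. Each nilpotent element lies in the nilradical $\frn_P$ of a parabolic subgroup $P$ that contains its centralizer.

\subsection{The global nilpotent cone}
Let $S\subset X$ be a finite, possibly empty, union of disjoint sections, and put $X^\circ=X-S$. Let $\Bun$ be the moduli stack of $G$-bundles on $X$ with an $N$-reduction along $S$. It is smooth over $R$ with affine diagonal. It is a $T^S$-torsor over the stack $\Bun_{G,B}$ of bundles with a $B$-reduction along $S$. A {\em chart} is a smooth map $U\to\Bun$ from a smooth affine $R$-scheme.

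A point of $T^*\Bun_k$ is a pair $(\cE,\ph)$, where $\ph$ is a section of $\cE(\frg)\ot\omega_{X_k}(S)$ whose residues lie in $\frb$ with respect to the given reductions. The {\em global nilpotent cone} $\cN\subset T^*\Bun_k$ is the closed conic subset where $\ph$ is nilpotent. For a chart $U$, let $\cN_U\subset T^*U_k$ be its pullback.

The next proof is Ginzburg's \cite{Gin}, with the marked points handled through relative positions as in \cite[\S3.4]{NY2}. Both references work in characteristic zero, so we give the details. For $S=\varnothing$ see also \cite[Appendix D]{AGKRRV}.

\begin{prop}\label{p:half}
For every chart $U$ we have $\dim\cN_U\le\dim U_k$.
\end{prop}
\begin{proof}
Let $C$ be a smooth dense open subset of an irreducible component of $\cN_U$. It carries a family $(\cE,\ph)$ on $C\times X_k$. At the generic point of $C\times X_k$, the field $\ph$ takes values in a single nilpotent orbit. By \S\ref{ss:groups}, that orbit has an equivariant morphism to $G/P$ for some $P$. This gives a $P$-reduction $\cE_P$ at the generic point with $\ph\in\cE_P(\frn_P)\ot\omega(S)$. No field extension is needed for this. By properness of $G/P$, the reduction extends over $C\times X_k$ after shrinking $C$. Shrink $C$ further so that, at each point of $S$, the relative position $w$ of the $P$-reduction and the $B$-reduction is constant.

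The residues of $\ph$ are nilpotent, so they lie in $\frn$. Thus $\ph$ comes from a covector on $\Bun_{G,B}$. The map $C\to\Bun_{G,B}$ factors through the stack of $P$-bundles with reductions to the smooth groups $P\cap wBw^{-1}$ along $S$. The tangent space of that stack is $H^1$ of a subsheaf of $\cE_P(\frp)$. Since $(\frn_P,\frp)=0$, the covector $\ph$ annihilates its image.

So the tautological $1$-form of $T^*U_k$ restricts to zero on $C$, and so does its differential. The tangent spaces of $C$ are therefore isotropic, and $\dim C\le\dim U_k$.
\end{proof}

\subsection{Smooth Hecke correspondences}\label{ss:Hk}
For a cocharacter $\lambda$ of $T$, let $\Gr^\lambda$ be the $L^+G$-orbit of $t^\lambda$ in the affine Grassmannian, and let $e$ be its relative dimension over $R$. Let $\Hk^\lambda$ classify $(x,\cE_1,\cE_2)$, where $x\in X^\circ$ and $\cE_2$ is a modification of $\cE_1\in\Bun$ at $x$ of type exactly $\lambda$. It has projections $h_i=(\cE_i,x)$ to $\Bun\times X^\circ$. We compactify it by a form of the gallery resolution of \cite{GL}.

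\begin{lemma}\label{l:resolution}
There is a stack $\wt\Hk{}^\lambda$ over $R$ containing $\Hk^\lambda$ as a dense open substack, and mapping properly and birationally to the closure of $\Hk^\lambda$ in the Hecke stack, such that
\begin{equation*}
h_1,h_2:\wt\Hk{}^\lambda\to\Bun\times X^\circ
\end{equation*}
are both smooth and projective of relative dimension $e$.
\end{lemma}
\begin{proof}
In the standard apartment, join the origin to its translate by $t^\lambda$. Subdivide this segment by points $a_0,\dots,a_l$: its two ends, and the points where it meets a wall not containing it. Let $\bP_i$ be the parahoric subgroup attached to $a_i$, and $\bQ_i$ the one attached to the open segment $(a_{i-1},a_i)$. Then $\bP_0=L^+G$ and $\bP_l=t^\lambda L^+Gt^{-\lambda}$, and
\begin{equation*}
\bP_0\cap\bP_l\subset\bQ_i\subset\bP_{i-1}\cap\bP_i.
\end{equation*}
These groups are defined over $\ZZ$ and are stable under changes of the coordinate $t$. For each such group $\bP$, let $\Bun_\bP\to X^\circ$ be the stack of bundles with level $\bP$ at a moving point. Both $\Bun_{\bP_0}$ and $\Bun_{\bP_l}$ are identified with $\Bun\times X^\circ$. Put
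\begin{equation*}
\wt\Hk{}^\lambda=\Bun_{\bQ_1}\times_{\Bun_{\bP_1}}\Bun_{\bQ_2}\times\cdots\times_{\Bun_{\bP_{l-1}}}\Bun_{\bQ_l}.
\end{equation*}
Each projection is a tower of partial flag bundles. Counting walls shows that its relative dimension is $\sum_{\alpha>0}|\langle\alpha,\lambda\rangle|=e$.

The inclusions $\bP_0\cap\bP_l\subset\bQ_i$ give a map $\Hk^\lambda\to\wt\Hk{}^\lambda$. It is an immersion, because its composite with the map to the Hecke stack is one. Source and target are smooth of the same relative dimension under $h_1$, so it is open. It is dense because the fibers of $h_1$ are irreducible.
\end{proof}

Write $h:\wt\Hk{}^\lambda\to\Bun$ for the map recording $\cE_1$.

\subsection{Modifications of Higgs fields}
Let $u=(x,\cE_1,\cE_2)$ be a $k$-point of $\Hk^\lambda$. We use the modification to identify Higgs fields on $\cE_1$ and $\cE_2$ away from $x$.

\begin{lemma}\label{l:regular}
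Let $\ph\in T^*_{\cE_1}\Bun_k$. The covector $dh(\ph)$ at $u$ lies in the image of $dh_2$ if and only if $\ph$ is regular at $x$ on $\cE_2$. In that case $dh(\ph)=dh_2(\ph,\tau)$ for a unique $\tau\in T_x^*X_k$.
\end{lemma}
\begin{proof}
Since $h_2$ is smooth, $dh_2$ is injective, and its image consists of the covectors vanishing along the fiber of $h_2$. So we may restrict to the substack $\Hk^\lambda_x$ where $x$ is fixed. Let $\frg_i$ be the sheaf of sections of $\cE_i(\frg)$ with values in $\frn$ along $S$. The tangent space of $\Hk_x^\lambda$ at $u$ is $H^1(X_k,\frg_1\cap\frg_2)$. By Serre duality, the two cotangent maps are the inclusions
\begin{equation*}
H^0(X_k,\frg_i^\vee\ot\omega)\subset H^0(X_k,(\frg_1\cap\frg_2)^\vee\ot\omega),\qquad i=1,2.
\end{equation*}
The lemma follows.
\end{proof}

Fix a basis of the cocharacter lattice of $T$. Let $\Xi$ be the finite set of cocharacters $\sum_{w\in W'}w\mu$, where $\mu$ is a basis element and $W'$ is a subgroup of $W$. The following construction is the one used in \cite{AGKRRV}.

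\begin{lemma}\label{l:modify}
Let $(\cE,\ph)\in T^*\Bun_k$ and $x\in X^\circ_k$ be $k$-points such that $\ph(x)$ is not nilpotent. There are $\lambda\in\Xi$ and $u=(x,\cE,\cE')\in\Hk^\lambda(k)$ with the following properties.
\begin{enumerate}
\item The field $\ph$ is regular on $\cE'$, and the covector $\tau$ of Lemma \ref{l:regular} is nonzero.
\item For $i=1,2$, consider the points of the fiber of $h_i|_{\Hk^\lambda}$ through $u$ at which $\ph$ is regular on both bundles. Then $u$ is isolated among them.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a coordinate $t$ at $x$. Trivialize $\cE$ on the formal disc so that $\ph=\ph(t)\,dt$, where $\ph(0)$ has Jordan decomposition $s+n$ with $s\in\frt$ and $n\in\frn$. Then $s\ne0$.

Let $W_s$ be generated by the reflections in the roots $\alpha$ with $d\alpha(s)=0$. It fixes $s$. Pick a basis element $\mu$ with $(s,d\mu)\ne0$, and put $\lambda=\sum_{w\in W_s}w\mu$. Since $p\nmid|W|$,
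\begin{equation}\label{nonzero}
(\ph(0),d\lambda)=(s,d\lambda)=|W_s|\,(s,d\mu)\ne0.
\end{equation}

Write $\frg=\frl\oplus\frv$, where $\frl$ is the zero weight space of $\Ad\circ\lambda$ and $\frv$ is the sum of the other weight spaces. As $\lambda$ is $W_s$-invariant, $\frl$ contains the centralizer of $s$. So $\ph(0)\in\frl$, and $\ad\,\ph(0)$ is invertible on $\frv$. Changing the trivialization order by order in $t$, we may therefore arrange that $\ph(t)\in\frl\tl t$.

Let $\cE'$ be the modification of $\cE$ by $t^\lambda$. Since $\Ad(t^\lambda)$ fixes $\ph$, this field is regular on $\cE'$. Now keep $\cE$ fixed, move $x$ to first order to $t=\epsilon$, and modify by
\begin{equation*}
(t-\epsilon)^\lambda=t^\lambda(1-\epsilon\,t^{-1}d\lambda).
\end{equation*}
This is a tangent vector at $u$ which is killed by $h$. Its image under $h_2$ is $(c,\partial_t)$, where $c$ is, up to sign, the class of the \v Cech cocycle $t^{-1}d\lambda$. Pairing it with $dh(\ph)=dh_2(\ph,\tau)$ gives
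\begin{equation*}
\tau(\partial_t)=\pm\mathrm{Res}_{t=0}\,(\ph(t),d\lambda)\,\frac{dt}{t}=\pm(\ph(0),d\lambda).
\end{equation*}
By \eqref{nonzero}, this proves (1).

The fiber of $h_1$ is $\Gr^\lambda_k$. We show that the locus where $\ph$ stays regular has zero tangent space at $t^\lambda$. A tangent vector is represented by $y\in\frg\tl t$ with $[y,\ph]\in\Ad(t^\lambda)\frg\tl t$. The operator $\ad\,\ph(t)$ is bijective on $\frv\tl t$ and commutes with $\Ad(t^\lambda)$. So it is bijective on $\frv\lr t$ and on $\Ad(t^\lambda)\frv\tl t$. Hence the $\frv$-component of $y$ lies in $\Ad(t^\lambda)\frv\tl t$. The $\frl$-component is fixed by $\Ad(t^\lambda)$. Thus $y\in\Ad(t^\lambda)\frg\tl t$, and the tangent vector is zero. The same argument with $-\lambda$ treats the fiber of $h_2$.
\end{proof}

\section{Hecke eigenmodules under completion}

In this section we determine at which radii a Hecke eigenmodule has nonempty support, and deduce the theorems of the Introduction.

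\subsection{Supports on the moduli of bundles}\label{ss:stack}
A holonomic $D$-module $\cM$ on $\Bun_K$ is a system of holonomic modules $\cM_U$ on the generic fibers of the charts, compatible with smooth pullback. Arithmetic $D$-modules on $\Bun_k$ are defined in the same way, using the formal schemes $\wh U$. By Lemma \ref{l:dagger}, the modules $\cM_U^\dagger$ form a holonomic arithmetic $D$-module $\cM^\dagger$.

Apply Lemma \ref{l:pull} to the two projections of $U\times_{\Bun}U'$. For $U'=U$, it shows that the covectors in $\ssupp_\rho(\cM_U)$ vanish along the fibers of $U_k\to\Bun_k$. For general $U'$, it shows that the sets $\ssupp_\rho(\cM_U)$ descend to a closed subset
\begin{equation*}
\ssupp_\rho(\cM)\subset T^*\Bun_k.
\end{equation*}

Over a quasi-compact open substack of $\Bun$ we can also choose compatible lattices. There the quasi-coherent sheaf $\cM$ is the union of its coherent subsheaves. Choose one, say $\cF$, that generates $\cM$ as a $D$-module on a surjective chart, and put $\cM_U^\circ=\cD_U\cF_U$. These lattices are compatible with a smooth map $f:U'\to U$ because $\cD_{U'}\to f^*\cD_U$ is surjective. By Lemma \ref{l:pull}, the Cohen--Macaulay loci of their reductions descend to a dense open subset of $\ssupp_\rho(\cM)$ over the given substack.

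\subsection{Supports of Hecke eigenmodules}
For $V\in\Rep(\dG)$, let $\IC_V$ be the corresponding $D$-module on the affine Grassmannian over $K$. Let
\begin{equation*}
H_V(\cM)=h_{2+}(\cM\,\wt\boxtimes\,\IC_V)
\end{equation*}
be the Hecke functor. It is normalized so that the trivial representation sends $\cM$ to $\cM\boxtimes\cO_{X_K^\circ}$. We apply the decomposition theorem to the resolution of Lemma \ref{l:resolution}, together with the geometric Satake equivalence. This gives finitely many irreducible representations $V_{\lambda,j}$ and integers $n_j$ with
\begin{equation}\label{decomp}
h_{2+}h^*\cM\simeq\bigoplus_jH_{V_{\lambda,j}}(\cM)[n_j].
\end{equation}
Since the resolutions are birational, every irreducible representation occurs for some $\lambda$.

Let $\sigma$ be a de Rham $\dG$-local system on $X_K^\circ$, with associated connections $V_\sigma$. Put
\begin{equation*}
\rad(\sigma)=\min_{V\neq0}\ \rad(V_\sigma).
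\end{equation*}
A lower bound on the radius is preserved by tensor products, duals, direct sums and subquotients. So the minimum is attained at any faithful $V$, and hence at some irreducible $V$.

A {\em Hecke eigenmodule} with eigenvalue $\sigma$ is a module $\cM$ with isomorphisms
\begin{equation}\label{eigen}
H_V(\cM)\simeq\cM\boxtimes V_\sigma
\end{equation}
that are functorial in $V$ and compatible with tensor products. In this subsection we use only the existence of these isomorphisms.

\begin{theorem}\label{th:main}
Let $\cM$ be a nonzero holonomic Hecke eigenmodule on $\Bun_K$ with eigenvalue $\sigma$. Assume that its support is stable under $T^S$. Let $\rho$ be admissible.
\begin{enumerate}
\item If $\rho<\rad(\sigma)$, then $\ssupp_\rho(\cM)$ is nonempty and contained in $\cN$.
\item If $\rho=\rad(\sigma)$, then $\ssupp_\rho(\cM)$ is nonempty and disjoint from the zero section.
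\item If $\rho>\rad(\sigma)$, then $\ssupp_\rho(\cM)$ is empty.
\end{enumerate}
\end{theorem}

The assumption on the support is vacuous for $S=\varnothing$, and it holds for all $T^S$-monodromic modules. We begin with three corollaries, in which $\cM$ and $\sigma$ are as in the theorem.

\begin{cor}\label{c:dagger}
We have $\cM^\dagger\ne0$ if and only if $\rad(\sigma)=1$.
\end{cor}
\begin{proof}
If $\rad(\sigma)<1$, use part (3) and Lemma \ref{l:dagger}(2). If $\rad(\sigma)=1$, the proof in \S\ref{sss:nonempty} gives a single chart on which $\ssupp_\rho(\cM)$ is nonempty for all admissible $\rho$. Apply Lemma \ref{l:dagger}(2) to that chart.
\end{proof}

\begin{cor}\label{c:radius}
Let $U$ be a chart such that $U_k$ is irreducible and $\cM_U$ is generically nonzero. Then $\rad(\cM_U)=\rad(\sigma)$. If this number is $1$, then $\cM^\dagger_U$ is, on a dense open subset of $U_k$, a convergent isocrystal whose rank is the generic rank of $\cM_U$.
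\end{cor}
\begin{proof}
By Proposition \ref{p:half}, the fiber of $\cN_U$ over the generic point of $U_k$ is finite. It is also conic, so it is $\{0\}$. If $\rad(\cM_U)<\rad(\sigma)$, then Lemma \ref{l:generic} with $\rho=\rad(\cM_U)$ gives a nonzero covector of $\ssupp_\rho(\cM_U)$ over that point. This contradicts (1). If $\rad(\sigma)<\rad(\cM_U)$, the same lemma with $\rho=\rad(\sigma)$ contradicts (2).

Suppose the radius is $1$. Shrink $U$ so that it has coordinates and $\cM_U$ is free over $\cO(U_K)$. For each admissible $\rho$, the lattice generated by a basis is bounded for the Gauss norm, hence finite over $\cO(U)$. Its completion is therefore its completion as an $\cO(U)$-module. So $\cM_U^\dagger=\cO_{\wh U}\ot_{\cO_U}\cM_U$.
\end{proof}

A connection over a number field satisfies {\em Bombieri's condition} if the sum $\sum_v\log(1/\rad_v)$ over the finite places converges, with the usual normalization of absolute values. This is one of the equivalent definitions of a $G$-connection \cite{AB}.

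\begin{cor}\label{c:Bombieri}
Suppose that $X$, $S$, $\sigma$ and $\cM$ are given over a number field. Let $U$ be a geometrically irreducible chart on which $\cM$ is generically nonzero. Then $\rad_v(\cM_U)=\rad_v(\sigma)$ for all but finitely many finite places $v$. In particular, $\cM_U$ satisfies Bombieri's condition if and only if $\sigma$ does.
\end{cor}
\begin{proof}
Spread out $X$, $S$ and $U\to\Bun$ over a localization of the ring of integers in which $|W|$ is invertible, so that $U$ has geometrically irreducible fibers. For each remaining $v$, apply Corollary \ref{c:radius} over the completed maximal unramified extension at $v$.
\end{proof}

We turn to the proof of Theorem \ref{th:main}. For a chart $U$ and a cocharacter $\lambda$, we use the notation
\begin{equation*}
Y=U\times X^\circ,\qquad Z=\wt\Hk{}^\lambda\times_{h_2,\,\Bun\times X^\circ}Y,\qquad f:Z\to Y.
\end{equation*}
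The map $f$ is smooth and projective of relative dimension $e$. Let $\cL$ be the pullback of $\cM$ along the smooth map $Z\to\Bun$ induced by $h$. By \eqref{decomp}, \eqref{eigen} and \eqref{box},
\begin{equation}\label{output}
\ssupp_\rho(f_+\cL)=\bigcup_j\ \ssupp_\rho(\cM_U)\times\ssupp_\rho\bigl((V_{\lambda,j})_\sigma\bigr).
\end{equation}

\sss{Nilpotence for $\rho<\rad(\sigma)$}\label{sss:nilp}
There are finitely many representations $V_{\lambda,j}$ with $\lambda\in\Xi$. By Lemma \ref{l:generic}, there is a dense open subset $X'\subset X_k^\circ$ over which all the sets $\ssupp_\rho((V_{\lambda,j})_\sigma)$ lie in the zero section.

Suppose that $\ssupp_\rho(\cM)\not\subset\cN$ over some quasi-compact open substack $\cU\subset\Bun$. Let $\cU'$ be the open substack of bundles $\cE_2$ such that $(x,\cE_1,\cE_2)$ lies in the image of $\wt\Hk{}^\lambda$ for some $\lambda\in\Xi$ and $\cE_1\in\cU$. It is quasi-compact. Choose compatible lattices as in \S\ref{ss:stack} over a quasi-compact open substack containing $\cU$ and $h(h_2^{-1}(\cU'\times X^\circ))$ for all $\lambda\in\Xi$.

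Since $\cN$ is closed, there is a $k$-point $(\cE,\ph)\in\ssupp_\rho(\cM)-\cN$ over $\cU$ in the Cohen--Macaulay locus. Choose $x\in X'(k)$ with $\ph(x)$ not nilpotent. Let $\lambda$, $u=(x,\cE,\cE')$ and $\tau\ne0$ be given by Lemma \ref{l:modify}. Take a chart $U$ of $\cU'$ with a $k$-point over $\cE'$. This lifts $u$ to a point of $Z_k$. Let $z\in T^*Z_k$ be the pullback of $\ph$ at that point. By Lemmas \ref{l:pull} and \ref{l:regular}, we have
\begin{equation*}
z\in\Sigma,\qquad f^\na(z)=\bigl((\cE',\ph),(x,\tau)\bigr).
\end{equation*}
We check the three hypotheses of Proposition \ref{p:push}(2). They are local at $z$, so we may work over the open substack $\Hk^\lambda$.

(a) A point of $\Sigma$ with the same image as $z$ is determined by its base point $(x,\cE_1,\cE')$ in the fiber of $h_2$. By Lemma \ref{l:regular}, $\ph$ must be regular on $\cE_1$. So $z$ is isolated, by Lemma \ref{l:modify}(2) with $i=2$.

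(b) The map $\ssupp_\rho(\cL)\to\ssupp_\rho(\cM)\times X_k^\circ$ is a base change of the smooth map $Z_k\to\Bun_k\times X_k^\circ$ induced by $h_1$. Its fiber through $z$ is smooth over the $e$-dimensional variety $h_1^{-1}(\cE,x)$. By Lemma \ref{l:regular} and Lemma \ref{l:modify}(2) with $i=1$, the set $\Sigma$ meets this fiber, near $z$, in the preimage of the single point $u$. That preimage has codimension $e$. The inequality for dimensions of fibers gives $\dim_z\Sigma\le\dim_z\ssupp_\rho(\cL)-e$.

(c) The pullback to $Z$ of the chosen lattices has Cohen--Macaulay reduction at $z$, by the choice of $(\cE,\ph)$.

Hence $f^\na(z)\in\ssupp_\rho(f_+\cL)$. Since $x\in X'$ and $\tau\ne0$, this contradicts \eqref{output}. So $\ssupp_\rho(\cM)\subset\cN$.

\sss{The radii $\rho\ge\rad(\sigma)$}
Suppose $\rad(\sigma)<1$, and let $\rho=\rad(\sigma)$, which is admissible. Choose an irreducible $V$ with $\rad(V_\sigma)=\rho$, and choose $\lambda$ such that $V$ occurs in \eqref{decomp}. By Lemma \ref{l:generic}, $\ssupp_\rho(V_\sigma)$ contains a $k$-point $(x,\tau)$ with $\tau\ne0$.

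Assume that $\ssupp_\rho(\cM)$ contains a point $(\cE',0)$ of the zero section. Take a chart $U$ through $\cE'$. By \eqref{output} and Proposition \ref{p:push}(1), there are a point of $\wt\Hk{}^\lambda_k$ and a Higgs field $\ph$ with $dh(\ph)=dh_2(0,\tau)$ at that point. The maps $h_1$ and $h_2$ have the same component in $X^\circ$, so this equation reads
\begin{equation*}
dh_1(\ph,0)=dh_1(0,\tau).
\end{equation*}
As $h_1$ is smooth, $dh_1$ is injective. This forces $\tau=0$, a contradiction. So $\ssupp_\rho(\cM)$ misses the zero section. Part (3) follows from Lemma \ref{l:mono}.

\sss{Nonemptiness for $\rho\le\rad(\sigma)$}\label{sss:nonempty}
We first find a chart $U$ such that the closure of the support of $\cM_U$ meets $U_k$. After a finite extension of $K$, the support of $\cM$ contains a $K$-point $\cE$. By Steinberg's theorem, after a further extension the underlying $G$-bundle is trivial on the complement of a divisor in $X_K$. Glue it to the trivial bundle on the complement of the closure of that divisor in $X$. The result is defined outside finitely many closed points of the regular surface $X$, so it extends to $X$ by \cite[Th\'eor\`eme 6.13]{CS}.

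The induced $B$-reductions along $S$ extend by properness of $G/B$. The $N$-reductions extend after we translate $\cE$ by an element of $T^S(K)$, and this translation preserves the support. We obtain an $R$-point of $\Bun$ whose generic fiber lies in the support of $\cM$. Since $R$ is strictly henselian, it lifts to a chart $U$.

Now apply Proposition \ref{p:persist} to $\cM_U$, with $\Lambda=\cN_U$ and $r=\rad(\sigma)$. Its hypotheses hold by Proposition \ref{p:half} and \S\ref{sss:nilp}. We get $\ssupp_\rho(\cM_U)\ne\varnothing$ for every admissible $\rho\le\rad(\sigma)$. Theorem \ref{th:main} is proved. \qed

\subsection{Existence of arithmetic Hecke eigenmodules}

\sss{Hecke functors}\label{sss:arith Hk}
The functor $H_V$ is built from an external product with $\IC_V$, descent along a torsor under a smooth group, and a proper direct image. All the spaces and maps involved are defined over $R$. The singular Schubert varieties are treated, as usual, by local embeddings into smooth schemes.

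The same recipe with the kernel $\IC_V^\dagger$ defines the Hecke functor for arithmetic $D$-modules. Independence of the embeddings is Berthelot's version of Kashiwara's theorem \cite{Be2,HS}. By Lemma \ref{l:dagger}(1), there is a natural isomorphism
\begin{equation*}
H_V(\cM^\dagger)\simeq H_V(\cM)^\dagger,
\end{equation*}
functorial in $\cM$ and in the kernel, and likewise for iterated Hecke functors. Applying $\dagger$ to \eqref{eigen} and to its compatibilities, we see that $\cM^\dagger$ is a Hecke eigenmodule with eigenvalue $V\mapsto V_\sigma^\dagger$. When $\rad(\sigma)=1$, the module $V_\sigma^\dagger$ is the convergent isocrystal on $X_k^\circ$ defined by $V_\sigma$, as in the proof of Corollary \ref{c:radius}.

\begin{remark}
For irreducible $V$, the kernel $\IC_V^\dagger$ is the one attached to $V$ by the Satake equivalence of Xu and Zhu \cite{XZ}. To see this, note that everything is defined over $\ZZ_p$. By Lemma \ref{l:dagger}(1), $\IC_V^\dagger$ is a direct summand of a cohomology module of the direct image of the structure sheaf from the equivariant resolution in \S\ref{ss:Hk}. So it belongs to their Satake category. The corresponding representation contains $V$, as one sees on the open orbit. Its dimension is that of the total cohomology of $\IC_V^\dagger$, which is $\dim V$ by Lemma \ref{l:dagger}(1) again.
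\end{remark}

\sss{Input from characteristic zero}\label{sss:input}
Now take $S=\varnothing$. We use the following consequence of the geometric Langlands equivalence \cite{GLC} and of \cite{AGKRRV,FR}; see the section on eigensheaves in \cite{GR1}. Let $\sigma$ be a geometrically irreducible de Rham $\dG$-local system on $X_K$. After a finite extension of $K$, there is a nonzero holonomic Hecke eigenmodule $\cM_\sigma$ on $\Bun_G(X_K)$ with eigenvalue $\sigma$. Here a square root of $\omega_{X_K}$ is used to remove the half-twist in \cite{GLC}. If $G$ has connected center and the genus is at least $2$, then the characteristic cycle of $\cM_\sigma$ is the global nilpotent cone \cite{GR1}.

A {\em convergent $\dG$-isocrystal} on $X_k$ is an exact tensor functor from $\Rep(\dG)$ to convergent isocrystals on $X_k/K$. It is {\em irreducible} if it admits no reduction to a proper parabolic subgroup over any finite extension of $K$.

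\begin{theorem}\label{th:exist}
Assume $p\nmid|W|$, and let $\sigma$ be an irreducible convergent $\dG$-isocrystal on $X_k$. After a finite extension of $K$, there is a nonzero holonomic arithmetic $D$-module on $\Bun_G(X_k)$ which is a Hecke eigenmodule with eigenvalue $\sigma$.

If $G$ has connected center and the genus is at least $2$, it can be chosen to be a convergent isocrystal on a dense open substack. Its rank there is the multiplicity of the zero section in the global nilpotent cone of $X_K$.
\end{theorem}
\begin{proof}
By rigid GAGA, convergent isocrystals on $X_k$ are the same as algebraic connections on $X_K$ of generic radius $1$. This class of connections is closed under subquotients. So $\sigma$ is a geometrically irreducible de Rham local system on $X_K$ with $\rad(\sigma)=1$.

Let $\cM_\sigma$ be as in \S\ref{sss:input}. Then $\cM_\sigma^\dagger$ is holonomic by Lemma \ref{l:dagger}. It is a Hecke eigenmodule with eigenvalue $\sigma$ by \S\ref{sss:arith Hk}, and it is nonzero by Corollary \ref{c:dagger}. The last assertion follows from Corollary \ref{c:radius}, because the generic rank of a holonomic module is the multiplicity of the zero section in its characteristic cycle.
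\end{proof}

\end{document}
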